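\documentclass[12pt,reqno]{amsart}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\roman*)}}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\kb}{\overline{k}}
\newcommand{\KK}{\mathbf K}
\newcommand{\DD}{\mathbf D}
\newcommand{\cF}{\mathcal F}

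\begin{document}

\title[Torsion zero-cycles over $p$-adic fields]{Torsion in Somekawa $K$-groups over $p$-adic fields and applications to zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Milnor $K$-groups of a $p$-adic field are uniquely divisible in degrees at least three. We prove an analogue for abelian varieties: the Somekawa $K$-group of three or more abelian varieties, with arbitrary reduction, is the direct sum of a $\Q$-vector space and a group of finite exponent. We deduce that the torsion of $\CH_0(X)$ has finite exponent whenever $X$ is dominated by a product of curves and $H^2(X,\mathcal O_X)=0$, and that it is finite if $X$ also has a split semistable model. The $p$-primary torsion is included. The proof uses the monodromy and the Frobenius weights of the two-step unipotent fundamental groups of curves.
\end{abstract}

\maketitle
\setcounter{section}{-1}
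\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety over a finite extension $k$ of $\Q_p$. If $X$ is a curve, the torsion subgroup of $\CH_0(X)$ is finite by Mattuck's theorem. It is also finite if $X$ is a surface with $H^2(X,\mathcal O_X)=0$ (cf.\ \cite{CTR}, \cite{CT}). Finiteness was long expected in general, until Asakura and Saito found counterexamples among generic surfaces of degree at least five in $\mathbb P^3$ (cf.\ \cite{AS}). Their torsion classes come from the transcendental part of $H^2$. Asakura and Sato then asked whether finiteness still holds for varieties defined over number fields, and proved it for one elliptic K3 surface (cf.\ \cite[Introduction]{ASato}).

These results concern codimension two, where the Merkurjev--Suslin theorem controls torsion by \'etale cohomology. It gives no such control for zero-cycles in dimension at least three. In particular, it does not answer the following question:
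\begin{center}
Can cohomology of degree at least three produce\\ torsion zero-cycles of unbounded order?
\end{center}
The theorem of Saito and Sato \cite{SS} describes $\CH_0(X)/n$ for $n$ prime to $p$ in every dimension, but does not bound the torsion of the divisible part. Recent results on torsion in other ranges of higher Chow groups can be found in \cite{GKR} and \cite{HS}.

For a product of curves, the contribution of degree $r$ to $\CH_0$ is a sum of Somekawa groups $K(k;A_1,\dots,A_r)$ of Jacobians (cf.\ \cite{Som}, \cite{RS}). If every $A_i$ is replaced by $\mathbb G_m$, one obtains the Milnor group $K^M_r(k)$, which Sivitskii proved to be uniquely divisible for $r\geq3$ (cf.\ \cite{Siv}). Under assumptions on the reduction of the $A_i$, Raskind and Spiess showed that $K(k;A_1,\dots,A_r)$ is the sum of a finite group and a divisible group for $r\geq 2$ (cf.\ \cite{RS}). This leaves the torsion of the divisible summand undetermined. We study two problems:
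\begin{enumerate}[label=(\Alph*)]
\item For abelian varieties $A_1,\dots,A_r$ with $r\geq3$, is the divisible part of $K(k;A_1,\dots,A_r)$ torsion-free?
\item Does the finiteness theorem for surfaces with $H^2(X,\mathcal O_X)=0$ extend to varieties that carry holomorphic forms of higher degree?
\end{enumerate}

Our first result answers (A), for every $p$ and every type of reduction.

\begin{introthm}[Theorem \ref{main}]
Let $A_1,\dots,A_r$ be abelian varieties over $k$, with $r\geq3$. Then $K(k;A_1,\dots,A_r)$ is the direct sum of a $\Q$-vector space and a group of finite exponent. The second summand is finite if $A_1\times\dots\times A_r$ has a split semistable model (cf.\ \S0), for example if all $A_i$ have good reduction.
\end{introthm}

Here is the method. A divisible class on a curve has a canonical system of $\ell$-power divisions. Divisible torsion appears when the divisions made on different curves disagree. We record the disagreement as a function on each curve mapping to $\prod A_i$, and this function is multilinear in the $r$ components of the map. The Merkurjev--Suslin theorem, applied to auxiliary products of two curves, shows that it is built from double $p$-adic integrals and piecewise quadratic functions on the reduction graph. We then show that such functions cannot depend multilinearly on three maps. The last step compares Frobenius eigenvalues, as Soul\'e did for cycles over finite fields (cf.\ \cite{Sou}).

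Theorem A gives the following answer to (B).

\begin{introthm}[Theorem \ref{dpc}]
Let $X$ be a smooth projective variety over $k$ such that $X_{\kb}$ is dominated by a product of curves and $H^2(X,\mathcal O_X)=0$. Then the Albanese kernel of $X$ is the direct sum of a $\Q$-vector space and a group of finite exponent. Hence $\CH_0(X)_{\rm tor}$ has finite exponent. It is finite if $X$ has a split semistable model.
\end{introthm}

\begin{introcor}[Corollary \ref{fermat}]
Let $X$ be a smooth diagonal hypersurface over $k$, of any degree and of dimension at least three. Then $\CH_0(X)_{\rm tor}$ has finite exponent, and it is finite if $X$ has good reduction.
\end{introcor}

For example, the Fermat quintic threefold has only finitely many torsion zero-cycles over any finite extension of $\Q_p$ with $p\neq5$. Without a split semistable model we obtain finite exponent but not finiteness. We do not settle (B) for varieties that are not dominated by products of curves.

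\section{Notation and conventions}

\noindent\textbf{Fields:}

Throughout, $k$ is a finite extension of $\Q_p$, and $L$ denotes a finite extension of $k$ inside a fixed algebraic closure $\kb$. The letter $\ell$ denotes a prime, which may equal $p$.

\medskip\noindent\textbf{Modules:}

An abelian group $M$ is called \emph{almost uniquely divisible} if $eM$ is uniquely divisible for some $e\geq1$. Equivalently, $M$ is the direct sum of a $\Q$-vector space and a group of finite exponent.

This property passes from $M$ to $M'$ if multiplication by some $m\geq1$ on $M'$ factors through $M$. Indeed, $em$ then kills $M'_{\rm tor}$. The image of $eM$ in $M'$ is divisible, hence torsion-free, and it equals $emM'$.

\medskip\noindent\textbf{Schemes:}

Varieties are geometrically integral. Curves are smooth, projective and connected unless stated otherwise. A \emph{split semistable model} is a regular flat projective model over the ring of integers whose special fibre is a reduced simple normal crossing divisor with geometrically irreducible components. The Albanese kernel $T(X)$ is the kernel of the Albanese map on the degree zero part of $\CH_0(X)$. ``Dominated'' refers to a dominant rational map.

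\medskip\noindent\textbf{Symbols:}

For abelian varieties $A_i$, the group $K(k;A_1,\dots,A_r)$ is generated by multilinear symbols $\{y_1,\dots,y_r\}_{L/k}$ with $y_i\in A_i(L)$. The relations are the projection formula and the following reciprocity law: for a curve $C$ over $k$ and morphisms $g_i\colon C\to A_i$, the map
\[
x\longmapsto\{g_1(x),\dots,g_r(x)\}_{k(x)/k}
\]
factors through $\Pic(C)$. In particular, the group is a quotient of $\CH_0(\prod A_i)$.

\medskip\noindent\textbf{Representations:}

Homology means $\Q_\ell$-homology over $\kb$. For a semistable representation $E$ of $G_L$, let $\DD(E)$ be its Weil--Deligne module if $\ell\neq p$, and $D_{\rm st}(E)$ if $\ell=p$. We enlarge $L$ freely, and normalize $N$ by a fixed valuation of $\kb$. For $\ell=p$ we fix a branch of the logarithm, and put $E_{\rm dR}=D_{\rm dR}(E)\otimes_L\kb$. Then $E^{G_L}$ consists of the elements of $\DD(E)$ that are fixed by $\varphi$, killed by $N$ and, if $\ell=p$, contained in $F^0$. Let $\DD_j(E)$ be the $\Q_\ell$-subspace on which $\varphi$ acts as it does on the standard generator of $\DD(\Q_\ell(j))$. Thus $N\DD_j\subseteq\DD_{j+1}$.

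\section{Zero-cycles of bounded degree over $p$-adic fields}

This section shows that $\CH_0$ of a variety with a split semistable model is generated by points of bounded degree. We lower the degree of a point by means of a curve of controlled genus and the Weil bound. Deligne used this idea for $\ell$-adic sheaves (cf.\ \cite{EK}).

\begin{lem}\label{curve}
Let $C/k$ be a geometrically connected curve with a split semistable model $\mathcal C$ and residue field $\F_Q$. Let $\gamma\geq1$ bound, for every component of $\mathcal C_s$, the sum of its genus and its number of geometric nodes. If $Q>25\gamma^2$, then $C(k)$ generates $\Pic(C)$.
\end{lem}
\begin{proof}
By the Weil bound, each component $\Gamma$ contains more than $2\gamma\sqrt Q$ rational points that are not nodes.

Let $\chi$ be a character of $\Pic(\mathcal C_s)$ that is trivial on all these points. On $\Gamma$ it defines a ray class character, with modulus the reduced divisor of nodes, which is trivial on a divisor of degree one. If this character were nontrivial, its sum over the rational points would have absolute value at most $2\gamma\sqrt Q$, again by the Weil bound. Hence $\chi=1$. So the sections of $\mathcal C$ generate $\Pic(\mathcal C_s)$.

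Let $\mathcal C_m$ be the reduction modulo $\pi^m$, for a uniformizer $\pi$. The kernel of $\Pic(\mathcal C_{m+1})\to\Pic(\mathcal C_m)$ is a quotient of $H^1(\mathcal C_s,\mathcal O)=H^0(\mathcal C_s,\omega)^\vee$. Two sections that agree modulo $\pi^m$ differ by a tangent vector, and their difference gives evaluation at this vector, up to sign. These functionals generate the group, since a section of $\omega$ that is nonzero on $\Gamma$ has at most $2\gamma$ zeros there.

Thus the sections generate every $\Pic(\mathcal C_m)$, and $C(k)$ generates a dense subgroup of $\Pic(C)$. This subgroup is open, because the Abel--Jacobi map on $C(k)^g$, with $g$ the genus, is a local isomorphism at a general point. It is therefore all of $\Pic(C)$.
\end{proof}

\begin{prop}\label{bounded}
If $Y/k$ has a split semistable model $\mathcal Y$, then $\CH_0(Y)$ is generated by closed points of bounded degree.
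\end{prop}
\begin{proof}
Put $d=\dim Y$, and let $\F_q$ be the residue field. By the moving lemma \cite[Theorem 2.3]{GLL}, a horizontal $1$-cycle on $\mathcal Y$ can be moved off the singular locus of $\mathcal Y_s$. So it suffices to treat points $x$ whose closure lies in the smooth locus. We show that such a point of large degree $n$ is equivalent to a combination of such points of smaller degree.

The ring of integers of $k(x)$ is monogenic over $\mathcal O_k$. Its spectrum $Z$ therefore embeds in the smooth locus of $\mathcal W=\mathcal Y\times\mathbb P^1$. Fix a projective embedding of $\mathcal W$, independent of $x$. The scheme $Z_s$ is curvilinear of length $n$, and its ideal sheaf is $n$-regular. Hence the forms of degree $n+1$ vanishing on $Z_s$ generate this ideal sheaf, define an immersion outside $Z_s$, and lift to forms vanishing on $Z$.

Over $\overline\F_q$, a general $d$-tuple of these forms is transversal to all strata of $\mathcal W_s$. Outside $Z_s$ this is Bertini's theorem. At a point of $Z_s$ it holds because their differentials span a space of dimension at least $d$.

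The bad $d$-tuples are the image of a linear projection. Its source is defined, in boundedly many affine charts, by boundedly many equations of degree $O(n)$. By B\'ezout's inequality, the bad tuples lie on a hypersurface whose degree is bounded by a polynomial in $n$. For large $n$ and $f\in\{n-1,n-2\}$, this degree is less than $q^f$. So there is a good tuple over $\F_{q^f}$.

Lift it to the unramified extension $k_f$ of degree $f$. We obtain a curve with a split semistable model containing the base change of $Z$. The genera of the components and the number of nodes are $O(n^{d+1})$, so Lemma \ref{curve} applies for large $n$. Pushing forward to $Y$ expresses $f[x]$ through points of degree at most $f$ that specialize to the smooth locus. Now subtract the two expressions, for $f=n-1$ and $f=n-2$.
\end{proof}

\begin{cor}\label{modn}
For $Y$ as in Proposition \ref{bounded} and $n\geq1$, the group $\CH_0(Y)/n$ is finite.
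\end{cor}
\begin{proof}
There are finitely many $L$ of bounded degree, and each $Y(L)$ is compact. So it suffices to show that $Y(L)\to\CH_0(Y_L)/n$ is locally constant. Given $x\in Y(L)$, choose a finite map $Y_L\to\mathbb P^d$, \'etale at $x$, such that the $d$ coordinate lines through the image of $x$ have smooth preimages. Any point near $x$ is joined to $x$ by $d$ short steps along curves close to these preimages. Each step is near the zero section of a family of Jacobians, so it is divisible by $n$.
\end{proof}

\section{Monodromy of the two-step fundamental group}

This section attaches a space of functions to a curve with a map to a Jacobian. We prove that these functions control the canonical divisions of zero-cycles on a product of two curves.

Fix $\ell$. For an abelian variety $A$ over $\kb$, let $\Lambda(A)$ be $\Lie A$, viewed as a $\Q_p$-vector space, if $\ell=p$. Put $\Lambda(A)=0$ otherwise. In both cases we have $\log\colon A(\kb)\to\Lambda(A)$. For a curve $C$ over $\kb$ with a base point $b$, we use the following notation:
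\begin{itemize}
\item $J$ is the Jacobian, $V=H_1(C)$, and $y(x)=\log([x]-[b])\in\Lambda(J)$;
\item $Z(C)$ is the space of $a=\sum a_x[x]\in\Div(C)\otimes\Q_\ell$ with $\sum a_x=0$ and $\sum a_xy(x)=0$;
\item $U$ is the two-step quotient of the $\Q_\ell$-unipotent fundamental group, and $\mathfrak u$ is its Lie algebra;
\item $W=[\mathfrak u,\mathfrak u]$, a quotient of $\bigwedge^2V$, so that $\mathfrak u/W=V$.
\end{itemize}
Paths are elements of the path torsors under $U$, composed from left to right. A bar denotes the image in $V$ or in a relative $H_1$.

We recall the Picard--Lefschetz description of the fundamental groupoid. For $\ell\neq p$ see \cite{AMO} and \cite{BD}. For $\ell=p$ see \cite{Vol} and \cite{KL}, together with the comparison theorems of \cite{AIK} and \cite{DN}.

\begin{thm}\label{PL}
Choose a semistable model of $C$ over a sufficiently large $L$, and let $x,x'\in C(L)$ have smooth reduction. A path $\gamma$ in the metric dual graph between their components determines a $\varphi$-fixed path $p_\gamma$ from $x$ to $x'$ in the realization $\DD$. This is compatible with composition and with refinement of the model, and the following hold:
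\begin{enumerate}
\item If $\gamma$ is constant, then $Np_\gamma=0$. If moreover $\ell=p$ and $x,x'$ have the same reduction, then $p_\gamma$ is parallel transport in their residue disc.
\item If $\gamma$ is an oriented edge $e$ of length $t$, then $Np_\gamma=t\delta_ep_\gamma$. Here $\delta_e$ is the logarithm of the loop around the node, and $N\delta_e=0$.
\item The sum of the $\delta_e$ over the edges leaving a component $\Gamma$ is $\pm\omega_\Gamma$. Here $\omega_\Gamma=\sum[\alpha_j,\beta_j]$ for a symplectic basis of $H_1(\Gamma)$, viewed in the weight $-1$ summand of $\DD(V)$.
\end{enumerate}
\end{thm}

The monodromy pairing of $J$ is nondegenerate. Hence $N\colon\DD_0(V)\to\DD_1(V)$ and $N^2\colon\DD_0(W)\to\DD_2(W)$ are bijective. It follows that there is a unique $\varphi$-fixed path $p_x$ from $b$ to $x$ such that
\[
Np_x=\nu(x)p_x,\qquad \nu(x)\in\DD_1(W),\qquad N\nu(x)=0.
\]
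This is Vologodsky's canonical path. The next lemma is the two-step case of a computation of Betts and Dogra \cite{BD}.

\begin{lem}\label{graph}
The function $\nu$ factors through the reduction graph and is a polynomial of degree at most two on each closed edge. Let $V'\subseteq V$ be the kernel of the map induced by a homomorphism from $J$ to an abelian variety. Modulo $[V',V']$, the following hold:
\begin{enumerate}
\item The second derivative of $\nu$ on $e$ vanishes if $\bar\delta_e\in\DD(V')$.
\item The sum of the outgoing slopes of $\nu$ at $\Gamma$ vanishes if $H_1(\Gamma)\subseteq\DD(V')$.
\end{enumerate}
\end{lem}
\begin{proof}
The factorization follows from Theorem \ref{PL}(i) and uniqueness. Let $x$ reduce to $\Gamma$, and let $e$ leave $\Gamma$. Transport $\delta_e$ to $b$ by $p_x$. Let $z_e\in\DD_0(\mathfrak u)$ be the unique element with $N\bar z_e=\bar\delta_e$ and $N^2z_e=0$.

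Follow $p_x$ by a segment of $e$ of length $t$, and multiply on the left by $\exp(-tz_e)$. The resulting path $p'$ satisfies
\[
(Np')p'^{-1}=\nu(x)+t(\delta_e-Nz_e)-\tfrac12t^2[z_e,\delta_e].
\]
The right side is central and killed by $N$, so it is the value of $\nu$ at distance $t$. If $\bar\delta_e\in\DD(V')$, then also $\bar z_e\in\DD(V')$, which gives (i). Since $\sum\bar\delta_e=0$, we have $\sum z_e=0$. So the sum of the slopes is $\pm\omega_\Gamma$, which gives (ii).
\end{proof}

Suppose that $\ell=p$. Choose a $\kb$-linear section $s$ of $\mathfrak u_{\rm dR}\to V_{\rm dR}/F^0=\Lie J$. By the compatibility of the Kummer map with the exponential (cf.\ \cite[\S3]{BK}), we can write
\begin{equation}\label{hodge}
p_x=\exp\bigl(s(y(x))+w(x)\bigr)\,q_x,
\end{equation}
where $q_x$ is a path in $F^0$ and $w(x)\in W_{\rm dR}$. The class of $w(x)$ in $W_{\rm dR}/F^0$ is well defined. For $\ell\neq p$ we put $w=0$.

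\begin{lem}\label{dense}
Let $\ell=p$. A polynomial over $\Q_p$ in $(y,w)\in\Lie J\times W_{\rm dR}/F^0$ that vanishes at $(y(x),w(x))$ for all $x$ in a disc is zero.
\end{lem}

Here a polynomial is a finite sum of $\Q_p$-multilinear forms evaluated on the diagonal. The lemma is a form of the density theorem for the unipotent Albanese map (cf.\ \cite{Kim}).

\begin{proof}
By Theorem \ref{PL}(i), the coordinates of $(y,w)$ on a small disc are power series in a local parameter, given by parallel transport. Embed the coefficients in $\mathbb C$. Up to translation by an element of $U_{\rm dR}$, these series are then a germ of the higher Albanese map to $U_{\rm dR}/F^0$ (cf.\ \cite{HZ}). Its analytic continuation is equivariant for the topological fundamental group, which is Zariski dense in $U_{\rm dR}$. So the series are algebraically independent over $\kb$.

Now restrict to the $L$-points of the disc, for any large $L$. The conjugates of the parameter over $\Q_p$ are independent analytic variables. Hence the series and all their conjugates are algebraically independent, which is the assertion.
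\end{proof}

\begin{defn}
Let $\cF$ be the space of functions $C(\kb)\to\Q_\ell$ of the form
\[
\text{const}+\alpha(y(x))+Q(y(x))+\beta(w(x))+\theta(\nu(x)),
\]
where $\alpha,\beta,\theta$ are $\Q_\ell$-linear and $Q$ is a quadratic form over $\Q_\ell$. A function $\text{const}+\alpha(y(x))$ is called \emph{affine}.

Let $g\colon C\to A$ be a map to an abelian variety, and put $V_g=\ker(V\to H_1(A))$. We choose $s$ \emph{adapted} to $g$, that is, so that $\bar s$ maps $\ker(\Lie J\to\Lie A)$ into $(V_g)_{\rm dR}$. Then $\cF(g)\subseteq\cF$ is the subspace defined by the conditions that $Q$ vanishes on $\ker(\Lambda(J)\to\Lambda(A))$ and that $\beta$ and $\theta$ vanish on $[V_g,V_g]$.
\end{defn}

The function $\nu$ is locally constant. By Lemma \ref{dense}, an element of $\cF$ therefore determines $\alpha$, $Q$, $\beta$ and its locally constant part.

We now define the canonical divisions. For an abelian group $M$, put
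\[
\widetilde M=\Hom_{\Z_\ell}(\Q_\ell,M\otimes\Z_\ell).
\]
Let $M$ be $A(L)$ or the Picard group of a curve over $L$. It is a product of copies of $\Z$ and $\Z_p$ with a finite group. Hence the kernel $M^0$ of the map from $M\otimes\Z_\ell$ to the $\ell$-adic completion $\widehat M$ is a $\Q_\ell$-vector space, and it equals $\ker(M\otimes\Q_\ell\to\widehat M\otimes\Q)$. Every homomorphism $h\colon M\to M'$ thus induces
\[
h^\sharp\colon M^0\to\widetilde{M'},\qquad h^\sharp(m)(t)=h(tm).
\]
An element of $Z(C)$ defined over $L$ has its class in $\Pic(C_L)^0$. So its image under a map from $C$ to a variety has a canonical lift to $\widetilde{\CH_0}$.

Let $C'$ be a second curve, with a base point $o$. Let $u_1,\dots,u_n\colon C\to C'$ be morphisms, and put $u_*=\sum u_{i*}$. Define $g\colon C\to\operatorname{Jac}(C')$ by $g(x)=\sum([u_i(x)]-[o])$. We call such a map $g$ \emph{split}. Every map to $\operatorname{Jac}(C')$ becomes split on a finite cover of $C$.

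Suppose that $a=\sum a_x[x]\in\Div(C)\otimes\Q_\ell$ annihilates $\cF(g)$. In particular,
\begin{equation}\label{moments}
a\in Z(C),\qquad \sum a_x\,y(x)\otimes g_*y(x)=0,
\end{equation}
where the tensor product is over $\Q_\ell$. Choose points $x_1,\dots,x_m$ such that the $y(x_j)$ form a basis of the span of the $y(x)$, for $x$ in the support of $a$. Write $y(x)=\sum\lambda_j(x)y(x_j)$, and put
\[
d_x=[x]-[b]-\sum_j\lambda_j(x)([x_j]-[b]),\qquad e_0=u_*a,\qquad e_j=\sum_xa_x\lambda_j(x)u_*[x].
\]
Then $d_x\in Z(C)$, and $e_0,\dots,e_m\in Z(C')$ by \eqref{moments}. On $S=C\times C'$ we have the identity of cycles
\begin{equation}\label{relation}
\sum_i(\mathrm{id},u_i)_*a=\sum_xa_x\,d_x\times u_*[x]+\sum_{j=1}^m([x_j]-[b])\times e_j+[b]\times e_0 .
\end{equation}
Every term has a canonical lift, taken along a graph, a horizontal fibre or a vertical fibre.

\begin{prop}\label{key}
For large $L$, the identity \eqref{relation} also holds for the canonical lifts to $\widetilde{\CH_0(S_L)}$.
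\end{prop}
\begin{proof}
Let $D\subset S$ be the union of the graphs of the $u_i$ and of the fibres through all points in use. Write the difference of the two sides of \eqref{relation} as $\sum\iota_{\alpha*}a_\alpha=0$, where $\iota_\alpha\colon D_\alpha\to D$ and $a_\alpha\in Z(D_\alpha)$.

The Kummer class of $a_\alpha$ vanishes and $H_1(D_\alpha)^{G_L}=0$. So $a_\alpha$ is the boundary of a unique $G_L$-invariant class $a_\alpha^\natural$ in the homology of $D_\alpha$ relative to a finite set of points. These classes add up to an element $\rho\in H_1(D)^{G_L}$.

\emph{Step 1. It suffices to find $T\in H_2(S,D)^{G_L}$ with $\partial T=\rho$.}

After scaling, the $a_\alpha$ are integral and are divisible by all powers of $\ell$ in $\Pic(D_{\alpha,L})\otimes\Z_\ell$. Together with their divisions, they define a class
\[
\xi\in\Bigl(\varprojlim H^3_{\mathcal M}(S_L,\Z/\ell^n(2))\Bigr)\otimes\Q
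\]
supported on $D$. Its Bockstein in $V_\ell\CH_0(S_L)\subseteq\widetilde{\CH_0(S_L)}$ is $\pm\sum\iota_\alpha^\sharp(a_\alpha)$. Its \'etale class comes from a class in $H^3_D(S_L,\Q_\ell(2))$ with geometric part $\rho$.

Suppose that $T$ exists. Then $\xi$ is geometrically trivial, and so has a class in $H^1(L,H_2(S))$. The image of this class in $H^1(L,H_2(S)/H_2(D))$ is the obstruction to lifting $\rho$ to an invariant class in $H_2(S,D)$ (cf.\ \cite[Lemma 9.5]{Jan}). It is therefore zero. So the class comes from constants on the components of $D$. These have zero Bockstein, and we subtract them from $\xi$.

Now the K\"unneth projector $\pi$ onto $h_1(C)\otimes h_1(C')$ kills the \'etale class of $\xi$. By the Merkurjev--Suslin theorem, $H^3_{\mathcal M}(S_L,\Z/\ell^n(2))$ injects into $H^3_{\text{\'et}}(S_L,\mu_{\ell^n}^{\otimes2})$ (cf.\ \cite{MS}, \cite{Sus}). Thus $\pi\xi=0$. The complementary summand of $\CH_0(S_L)$ is $\Z\oplus J(L)\oplus\operatorname{Jac}(C')(L)$, which has finite torsion. Hence the Bockstein of $\xi$ vanishes.

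\emph{Step 2. Construction of $T$.}

For a topological path $\gamma$ from $b$ to $x$, let $[\gamma]$ be the triangle $\{(\gamma(t),\gamma(t')):t\leq t'\}$. We regard it as a class in $H_2$ of $C\times C$ relative to the diagonal and the relevant fibres. It satisfies
\begin{equation}\label{triangle}
\partial[\gamma]=\Delta_*\bar\gamma-\bar\gamma\times[x]-[b]\times\bar\gamma,\qquad
[\eta\gamma]=[\eta]+[\gamma]+\bar\eta\times\bar\gamma
\end{equation}
for any loop $\eta$ at $b$. By Beilinson's construction (cf.\ \cite[\S3]{DG}), $\gamma\mapsto[\gamma]$ extends to a Galois-equivariant linear map on the path module modulo the cube of the augmentation ideal. So \eqref{triangle} holds in every realization. The map sends $[v,v']\gamma$ to $v\times v'-v'\times v$. Consequently $1\times u_*$ kills the contribution of $[V_g,V_g]$.

For $z\in Z(C)$, the element $\sum z_x\bar p_x$ is $\varphi$-fixed and killed by $N$. For $\ell=p$ it lies in $F^0$ by \eqref{hodge}. Hence it equals $z^\natural$. In the same way, \eqref{moments} and the choice of $s$ give $e_j^\natural=\sum a_x\lambda_j(x)u_*\bar p_x$ for $j\geq1$. Put
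\[
T=(1\times u_*)\sum_xa_x[p_x]-\sum_{j=1}^m\bar p_{x_j}\times e_j^\natural\ \in\ \DD(H_2(S,D)).
\]
By \eqref{triangle}, $\partial T=\rho$. The element $T$ is $\varphi$-fixed. Moreover, $NT$ is the image of $\sum a_x\nu(x)$. This sum lies in $[V_g,V_g]$ because $a$ annihilates $\cF(g)$. So $NT=0$.

Let $\ell=p$, and put $v_x=\bar s(y(x))$. By \eqref{hodge} and \eqref{triangle},
\[
[p_x]\equiv[s(y(x))+w(x)]+v_x\times\bar p_x-\tfrac12v_x\times v_x\pmod{F^0}.
\]
Multiply by $a_x$, sum, and apply $1\times u_*$. The first term then lies in $F^0$, since $\sum a_xy(x)=0$ and $\sum a_xw(x)\in F^0+[V_g,V_g]$. The third term vanishes by \eqref{moments}. The second term becomes $\sum v_{x_j}\times e_j^\natural$, which is congruent to $\sum\bar p_{x_j}\times e_j^\natural$ modulo $F^0$. Thus $T\in F^0$, and $T$ is $G_L$-invariant.
\end{proof}

\section{Torsion in Somekawa $K$-groups and in Chow groups}

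This section proves the results announced in the Introduction. Until Theorem \ref{main}, let $r\geq3$, and let $A_i$ be the Jacobian of a curve $C_i/k$ with a rational point, for $1\leq i\leq r$. We use the following notation:
\begin{itemize}
\item $\KK=K(k;A_1,\dots,A_r)$, $A=\prod A_i$ and $\Lambda_i=\Lambda(A_i)$;
\item $P=\bigotimes_i(A_i(\kb)\otimes\Q_\ell)$, the tensor product being over $\Q_\ell$;
\item $P_i\subseteq P$ is the subspace obtained by replacing the $i$-th factor by the kernel of its map to $\Lambda_i$.
\end{itemize}
Thus $P/\sum P_i=\bigotimes\Lambda_i$.

Let $C$ be a curve over $\kb$, and let $g=(g_i)\colon C\to A$. We say that $g$ is \emph{generating in} $I\subseteq\{1,\dots,r\}$ if $J\to\prod_{i\in I}A_i$ is surjective. In that case we choose $s$ adapted to all $g_i$ with $i\in I$, using an isogeny decomposition of $J$. We write $y_i=g_{i*}y$ for $i\in I$.

Define $\Phi_g\colon Z(C)\to P$ by $\Phi_g(a)=\sum a_x\bigotimes g_i(x)$. If $C$, $g$ and $a$ are defined over $L$, reciprocity gives a homomorphism $h\colon\Pic(C_L)\to\KK$. Put
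\[
\sigma_g(a)=[L:k]^{-1}h^\sharp(a)\in\widetilde\KK.
\]
By the projection formula, this is independent of $L$. Applying $\sharp$ in the $i$-th entry of the symbol defines $\sigma_i\colon P_i\to\widetilde\KK$ in the same way.

A $\Z_\ell$-bilinear map on two $\Q_\ell$-vector spaces takes the same value on $(tv,v')$ and $(v,tv')$ for all $t\in\Q_\ell$. Hence $\sigma_i=\sigma_j$ on $P_i\cap P_j$. The $P_i$ are coordinate subspaces for a suitable basis of $P$. So the $\sigma_i$ glue to a map $\sigma\colon\sum P_i\to\widetilde\KK$.

\begin{prop}\label{glue}
For every linear form $c\colon\widetilde\KK\to\Q_\ell$, there is a linear form $c'\colon P\to\Q_\ell$ such that $c\circ\sigma_g=c'\circ\Phi_g$ for all $C$ and $g$.
\end{prop}

The proof takes up the next three lemmas. Start with any extension $c'$ of $c\circ\sigma$, and put
\[
f_g=c\circ\sigma_g-c'\circ\Phi_g\in Z(C)^\vee .
\]
We regard $f_g$ as a function on $C(\kb)$ modulo affine functions.

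\begin{lem}\label{formal}
The following assertions hold:
\begin{enumerate}
\item $f_g$ is additive in each $g_i$ and is compatible with pull-back along finite maps of curves.
\item If $g_i$ is a constant $z$, then $f_g$ depends only on $\log z\in\Lambda_i$, and does so $\Q_\ell$-linearly.
\item If at most one $g_i$ is nonconstant, then $f_g=0$.
\item Suppose that $g_i$ is split. Let $F(x,z)$ be linear in $z\in\Lambda_i$ and represent the class obtained from $f_g$ by replacing $g_i$ with $z$. Then
\[
f_g(x)-F(x,\log g_i(x))\in\cF(g_i).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Assertion (i) follows from the definitions. For (ii), take $z$ in the kernel of $A_i(\kb)\otimes\Q_\ell\to\Lambda_i$. The remark on bilinear maps shows that lifting along $C$ and lifting in the $i$-th entry give the same result. In (iii) we have $\sigma_g=\sigma_i\circ\Phi_g$ for the nonconstant entry $i$.

For (iv), let $a$ annihilate $\cF(g_i)$. Map $C\times C_i$ to $A$, using $g_j$ on the first factor for $j\neq i$ and the Abel--Jacobi map on the second. Push the identity of Proposition \ref{key} to $\widetilde\KK$ and apply $c$. Then subtract the result of applying $c'$ to the image of \eqref{relation} in $P$. The vertical terms disappear by (iii), and we get
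\[
f_g(a)=\sum_xa_xF(d_x,\log g_i(x))=\sum_xa_xF(x,\log g_i(x)).
\]
The second equality follows from \eqref{moments}. The space $\cF(g_i)$ consists of all linear forms composed with a single map from $C(\kb)$ to a vector space. So it equals its double annihilator, and (iv) follows.
\end{proof}

We shall pass to covers as follows. Given two curves, a smooth ample curve in their product covers both, and its Jacobian surjects onto the product of theirs. Apply this to $C$ and a curve generating $A$. On the resulting cover we can write $g_i=(g_i+h_i)-h_i$, and every tuple with entries chosen from the pairs $\{g_i+h_i,h_i\}$ is generating. A further cover makes all these maps split. Pull-back is injective on $Z(C)^\vee$. So, by Lemma \ref{formal}(i), multilinear identities for $f_g$ need only be checked on split generating tuples.

\begin{lem}\label{two}
The form $c'$ can be chosen so that $f_g=0$ whenever at most two $g_i$ are nonconstant.
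\end{lem}
\begin{proof}
For $\ell\neq p$ this follows from Lemma \ref{formal}(ii), because $r\geq3$. Let $\ell=p$, and take $g$ split and generating in $\{1,\dots,r\}$. Replace $g_4,\dots,g_r$ by constants, which we omit from the notation.

If $g_3$ is also replaced by a constant $z$, Lemma \ref{formal}(iii) and (iv) place the resulting function in $\cF(g_1)\cap\cF(g_2)$. Its quadratic part vanishes where $y_1=0$ and where $y_2=0$. So it has a representative
\[
F^{12}(x,z)=\mu^{12}(y_1(x),y_2(x),z)+\beta^{12}(w(x),z)+\theta^{12}(x,z),
\]
where $\mu^{12}$ and $\beta^{12}$ are multilinear, and $\theta^{12}$ is locally constant in $x$ and linear in $z$. Define $F^{23}$ similarly, with a constant in the first entry. Lemma \ref{formal}(iv), applied with $i=3$ and with $i=1$, gives
\[
F^{12}(x,y_3(x))-F^{23}(x,y_1(x))\in\cF.
\]
Compare coefficients on small discs by Lemma \ref{dense}, noting that $y_1,y_2,y_3$ are independent variables. The cubic terms give $\mu^{12}=\mu^{23}$. The terms bilinear in $w$ and $y$ give $\beta^{12}=0$. The linear part of an element of $\cF$ is the same on every disc, so $\theta^{12}(x,z)$ is independent of $x$. Thus $F^{12}$ equals $\mu^{12}$ modulo affine functions.

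The form $\mu^{12}$ is also multilinear in the omitted constants. It depends only on $(g_1,g_2)$ and is unchanged on covers. Let $g'$ be a second generating tuple, and pass to a common cover whose Jacobian surjects onto $A\times A$. Additivity in the first entry gives
\[
\mu^{12}_{g_1+g_1',\,g_2}(y_1+y_1',y_2,z)=\mu^{12}_{g_1,\,g_2}(y_1,y_2,z)+\mu^{12}_{g_1',\,g_2}(y_1',y_2,z).
\]
Hence these three forms are equal. The same argument applies to the second entry, so $\mu^{12}$ is independent of $C$ and $g$.

All of this holds for any three indices. The forms $\mu^{ij}$ are therefore equal to a single linear form $\mu$ on $\bigotimes\Lambda_i$. Replace $c'$ by $c'+\mu$.
\end{proof}

\begin{lem}\label{three}
With this choice of $c'$, we have $f_g=0$ for every $g$.
\end{lem}
\begin{proof}
Fix constants in the entries outside a set $I$, and argue by induction on $m=|I|$. We may assume that $m\geq3$. By the induction hypothesis and Lemma \ref{formal}(iv),
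\begin{equation}\label{all}
f_g\in\cF(g_i)\quad\text{for all }i\in I,\text{ whenever $g$ is split.}
\end{equation}

\emph{Step 1. Reduction to the graph.}

Suppose that $g$ is split and generating in $I$. A quadratic form vanishing on three subspaces $\{y_i=0\}$, for independent $y_i$, is zero. Likewise, any three of the subspaces $\bigwedge^2V_{g_i}$ span $\bigwedge^2V$. So \eqref{all} shows that $f_g$ has a locally constant representative. By additivity, the same holds for every $g$ on a sufficiently large cover.

This representative is unique up to a constant, and from now on $f_g$ denotes it. By \eqref{all}, for each $i\in I$ it can be written as $\text{const}+\theta_i\circ\nu$, with $\theta_i$ vanishing on $[V_{g_i},V_{g_i}]$. So Lemma \ref{graph} applies to $f_g$, with $V'=V_{g_i}$, for every $i\in I$.

Let $\Omega$ be an algebraic closure of $\kb(C)$. We view the $g_i$ as points of $A_i(\Omega)$, and compute on curves whose function fields are sufficiently large subfields of $\Omega$. We use the fact that finite maps induce harmonic morphisms of suitable reduction graphs (cf.\ \cite{ABBR}).

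\emph{Step 2. The second derivatives vanish.}

Fix a germ $e$ of an oriented edge at a vertex. It defines a valuation of rank two, which we extend to $\Omega$. Choose $t\in\kb(C)$ whose reduction is a uniformizer at the corresponding node. Then the valuation $\tau$ of $t$ is a linear coordinate on $e$ in every cover. Put
\[
D(g)=\frac{d^2f_g}{d\tau^2},\qquad
\delta(g_i)=\frac{g_{i*}\bar\delta_e}{\text{slope of $\tau$ on $e$}}.
\]
Both quantities are unchanged on covers, because the numerator and the denominator of $\delta(g_i)$ are multiplied by the same expansion factor. The function $D$ is additive in each $g_i$, and $\delta$ is additive. By Lemma \ref{graph}(i), $D(g)=0$ if some $\delta(g_i)$ with $i\in I$ is zero.

The $\kb$-linear map $t\mapsto t^2$ extends to an automorphism $\psi$ of $\Omega$. We can choose $\psi$ to preserve our valuation ring, since the Galois group of $\Omega/\kb(t)$ is transitive on the extensions of a valuation. By transport of structure,
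\[
D(\psi g)=4D(g),\qquad\delta(\psi g_i)=2\delta(g_i).
\]
The second equality gives $D(\psi g)=2^mD(g)$. Since $m\geq3$, we obtain $D(g)=0$.

\emph{Step 3. The sums of slopes vanish.}

Fix a component $\Gamma$, and extend its valuation to $\Omega$. Let $B_i$ be the abelian quotient of the semi-abelian reduction of $A_i$. The map $g_i$ induces a homomorphism $\operatorname{Jac}(\Gamma)\to B_i$, that is, a map $\bar g_i\colon\Gamma\to B_i$ up to translation. This is additive in $g_i$ and compatible with covers.

Choose a finite field $\F_q$ over which $\Gamma$, the $B_i$ and the $\bar g_i$ are defined. Let $t\in\kb(C)$ lift a separating transcendental element of $\F_q(\Gamma)$. Define $M(g)$ as the sum of the outgoing slopes of $f_g$ at the chosen vertex, divided by the local degree there of the map $t$ to $\mathbb P^1$. By harmonicity, $M(g)$ is unchanged on covers. It is additive in each $g_i$. By Lemma \ref{graph}(ii), it vanishes if some $\bar g_i$ with $i\in I$ is constant.

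Extend $t\mapsto t^q$ to a $\kb$-automorphism $\psi$ of $\Omega$ that preserves the valuation. The decomposition group surjects onto the residual automorphism group. So we can arrange that $\psi$ induces pull-back by the $q$-Frobenius morphism on the function field of $\Gamma$. Then
\[
M(\psi g)=qM(g),\qquad\overline{\psi^jg_i}=\mathrm{Frob}_{B_i}^j\circ\bar g_i\quad(j\geq0).
\]
Let $\chi_i$ be the characteristic polynomial of $\mathrm{Frob}_{B_i}$. The rule $(R_i)\mapsto M((R_i(\psi)g_i))$ defines an additive map
\[
\bigotimes_{i\in I}\Z[T]/(\chi_i)\longrightarrow\Q_\ell ,
\]
and composing it with $T\otimes\dots\otimes T$ multiplies it by $q$. By Weil's theorem, all eigenvalues of $T\otimes\dots\otimes T$ have absolute value $q^{m/2}>q$. Hence the map is zero, and $M(g)=0$.

By Steps 2 and 3, $f_g$ lies in the kernel of the Laplacian of a connected graph with positive rational edge lengths. Over $\Q$, and hence over $\Q_\ell$, this kernel consists of the constants.
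\end{proof}

This proves Proposition \ref{glue}.

\begin{thm}\label{main}
Let $A_1,\dots,A_r$ be arbitrary abelian varieties over $k$, with $r\geq3$. Then $\KK=K(k;A_1,\dots,A_r)$ is almost uniquely divisible. If $\prod A_i$ has a split semistable model, then $\KK_{\rm tor}$ is finite.
\end{thm}
\begin{proof}
For the first assertion we may, by \S0, extend $k$ and replace each $A_i$ by a Jacobian of which it is an isogeny factor. We are then in the setting above.

Fix $\ell$. Let $\mathcal N\subseteq\widetilde\KK$ be the span of all $\sigma_g(a)$. Let $N_\ell\subseteq\KK\otimes\Z_\ell$ be its image under evaluation at $1$.

The subspaces $\Phi_g(Z(C))$ span $P$. Indeed, the curve $C_i$, with constants in the other entries, gives $P_i$. If $g$ is generating, then $Z(C)$ surjects onto $\bigotimes\Lambda_i$, because a nonzero multilinear form in the $\log g_i(x)$ is not an affine function, by Lemma \ref{dense}. Consequently $\mathcal N\to\KK\otimes\Q_\ell$ is surjective.

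We show that it is also injective. Take $c$ and $c'$ as in Proposition \ref{glue}. If $a$ is principal, then $\sigma_g(a)=0$, so $c'$ kills $\Phi_g(a)$. Conjugating $(C,g,a)$ by $G_k$ does not change $\sigma_g(a)$, so $c'$ is $G_k$-invariant. Hence
\[
\{z_1,\dots,z_r\}_{L/k}\longmapsto[L:k]\,c'(z_1\otimes\dots\otimes z_r)
\]
defines a linear form on $\KK\otimes\Q_\ell$, and its pull-back to $\mathcal N$ is $c$. As $c$ is arbitrary, injectivity follows. Thus $N_\ell$ is uniquely divisible, and
\[
M_\ell=(\KK\otimes\Z_\ell)/N_\ell
\]
is a torsion group.

It remains to bound the exponent of $M_\ell$ uniformly in $\ell$. By \cite[Theorem 6.5]{dJ}, $A$ has an alteration that admits a split semistable model over a finite extension of $k$. Let $e$ be its degree over $A$. By Proposition \ref{bounded}, $e\KK$ lies in the subgroup generated by symbols over finitely many fields $L$.

Modulo $N_\ell$, a symbol depends only on the images of its entries in the $\ell$-adic completions. So $eM_\ell$ is a subquotient of the finite sum
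\[
\bigoplus_L\widehat{A_1(L)}\otimes_{\Z_\ell}\dots\otimes_{\Z_\ell}\widehat{A_r(L)}.
\]
This module is finitely generated over $\Z_\ell$, and it is zero for almost all $\ell$. Hence one integer $e'$ kills every $M_\ell$. Then $(e'\KK)\otimes\Z_\ell=N_\ell$ for all $\ell$, and $e'\KK$ is uniquely divisible.

Finally, a torsion subgroup of exponent $n$ injects into the quotient of the group by $n$. So the second assertion follows from Corollary \ref{modn} and the surjection $\CH_0(\prod A_i)\to\KK$.
\end{proof}

\begin{thm}\label{dpc}
Let $X/k$ be a smooth projective variety such that $X_{\kb}$ is dominated by a product of curves and $H^2(X,\mathcal O_X)=0$. Then $T(X)$ is almost uniquely divisible, and $\CH_0(X)_{\rm tor}$ has finite exponent. If $X$ has a split semistable model, then $\CH_0(X)_{\rm tor}$ is finite.
\end{thm}
\begin{proof}
For the first assertion we may extend $k$. So let $Y=\prod C_i$ dominate $X$, where each $C_i$ has a rational point. Resolve the indeterminacy, and cut by ample divisors to get a generically finite map to $X$. Since $\CH_0$ is a birational invariant, we obtain correspondences $\alpha$ from $X$ to $Y$ and $\beta$ from $Y$ to $X$ such that $\beta\alpha$ acts on $\CH_0(X)$ as a positive integer.

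We work in the category of abelian groups with morphisms tensored with $\Q$, where correspondences with rational coefficients act. Rescale $\alpha$ so that $\beta\alpha=1$. Then $\varepsilon=\alpha\beta$ is an idempotent on $T(Y)$. The K\"unneth decomposition gives (cf.\ \cite[\S2]{RS})
\[
T(Y)=\bigoplus_{|I|\geq2}K\bigl(k;(\operatorname{Jac}C_i)_{i\in I}\bigr)=T_2\oplus T_{\geq3},
\]
where $T_2$ collects the terms with $|I|=2$. By Theorem \ref{main}, $T_{\geq3}$ is almost uniquely divisible.

The summand $T_2$ comes from the motive $\bigoplus_{i<j}h_1(C_i)\otimes h_1(C_j)$. Fix an embedding $\kb\subset\mathbb C$. By the Lefschetz $(1,1)$ theorem, after extending $k$ this motive is the sum of Lefschetz motives and a motive $\mathfrak t$ with no nonzero Hodge class. The Lefschetz motives carry no zero-cycles.

The endomorphism of $\mathfrak t$ induced by $\alpha\beta$ kills holomorphic $2$-forms, because $H^0(X,\Omega_X^2)=0$. Its image in cohomology is therefore of type $(1,1)$, hence zero. By Kimura's nilpotence theorem for motives of products of curves (cf.\ \cite{Kimura}), this endomorphism is nilpotent.

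Modulo morphisms that factor through a finite power of $T_{\geq3}$, the idempotent $\varepsilon$ is thus nilpotent, and so it is zero. Therefore $1=\beta\varepsilon\alpha$ factors through such a power. By \S0, $T(X)$ is almost uniquely divisible.

The Albanese variety has finitely many rational torsion points, so $\CH_0(X)_{\rm tor}$ has finite exponent. The last assertion follows from Corollary \ref{modn}, as in Theorem \ref{main}.
\end{proof}

\begin{cor}\label{fermat}
Let $X\subset\mathbb P^{d+1}_k$ be defined by $\sum a_ix_i^m=0$, with all $a_i\in k^\times$ and $d\geq3$. Then the degree zero part of $\CH_0(X)$ is almost uniquely divisible. Its torsion subgroup is finite if $X$ has a smooth projective model.
\end{cor}
\begin{proof}
Over $\kb$, the variety $X$ is dominated by a product of Fermat curves (cf.\ \cite{SK}). Moreover $H^1(X,\mathcal O_X)=H^2(X,\mathcal O_X)=0$. Apply Theorem \ref{dpc}.
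\end{proof}

\end{document}
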